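\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}
\theoremstyle{plain}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\title[]{Global curves of V-states for the generalized quasi-geostrophic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For every $\alpha\in]0,2[$ and $m\ge2$ we continue the $m$-fold V-states of the generalized SQG equation into a global curve of simply connected patches with analytic boundary, and we classify the ways in which this curve can end. Unless the patches collapse to zero area, they accumulate at a singular V-state whose singularities lie on the axes of symmetry. For $\alpha<1$ the boundary approaches stagnation, and a limit without self-contact has cusps or corners of an explicit angle. For $\alpha\ge1$, which includes SQG, the limit is never a Lipschitz domain.
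\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
This paper concerns rotating patches of large amplitude for the generalized surface quasi-geostrophic equation
\begin{equation}\label{E}
\partial_t\theta+v\cdot\nabla\theta=0,\qquad v=-\nabla^\perp(K*\theta),\qquad K(x)=\frac{c_\alpha}{|x|^{\alpha}},
\end{equation}
where $x\in\RR^2$, $\alpha\in]0,2[$ and $c_\alpha=\frac{\Gamma(\alpha/2)}{2^{2-\alpha}\pi\Gamma(1-\alpha/2)}$. The value $\alpha=1$ gives the SQG equation, and the limit $\alpha=0$ gives the Euler equations. A bounded open set $D$ is a \emph{V-state} with angular velocity $\Omega$ if the relative stream function
\begin{equation}\label{Psi}
\Psi(x)\triangleq\psi_D(x)+\tfrac12\Omega|x|^2,\qquad \psi_D\triangleq K*\one_D,
\end{equation}
is constant on $\partial D$. The patch $\one_D$ then rotates rigidly under \eqref{E}.

For the Euler equations, $m$-fold V-states near the disc were obtained by Burbea \cite{B} and by Hmidi, Mateu and Verdera \cite{HMV}. Computations \cite{WOZ} indicate that for $m\ge3$ these branches end at patches with right-angle corners, and Overman \cite{O} found by an asymptotic analysis that a corner must be a right angle or a cusp. Wang, Zhang and Zhou \cite{WZZ} proved that the singular points of Lipschitz V-states are right angles, and Huang, Tong and Zheng \cite{HTZ} constructed such V-states for $m\ge12$. Hassainia, Masmoudi and Wheeler \cite{HMW} continued Burbea's branches globally among polar graphs and showed that $\min_{\partial D}|\partial_r\Psi|$ tends to zero along them. Their conjecture that the branches converge to patches with corners remains open.

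For $\alpha\in]0,1[$, Hassainia and Hmidi \cite{HH} proved that a local curve of $m$-fold V-states of class $C^{2-\alpha}$ bifurcates from the unit disc $\DD$ at the angular velocity
\begin{equation}\label{Om}
\Omega_m^\alpha\triangleq c_\alpha\int_0^{2\pi}\frac{\cos h-\cos mh}{(2\sin(h/2))^\alpha}\,dh .
\end{equation}
Castro, C\'ordoba and G\'omez-Serrano extended this to $\alpha\in[1,2[$ in \cite{CCG1}, and proved in \cite{CCG2} that the boundaries near the disc are analytic. More general kernels are treated in \cite{HXX}, and numerical experiments on the ends of the branches are reported in \cite{HHH}. By \cite{GPSY}, a simply connected V-state of class $C^1$ with $\Omega\le0$ is a disc. Recently Bai, Xue and Xue \cite{BXX} showed that touching \emph{travelling} pairs of graph type exist exactly when $\alpha<1$, and determined the contact angle of the energy maximizers. To our knowledge, simply connected V-states with $\alpha>0$ have so far been constructed only near the disc.

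We prove a global result for all $\alpha\in]0,2[$. Here is a short version; the complete statement is Theorem \ref{thm2}. For $\alpha\in]0,1[$, let $\beta_\alpha\in]0,\frac\pi2[$ be the unique zero in $[0,\pi]$ of
\begin{equation}\label{Ja}
J_\alpha(\beta)\triangleq\int_0^\infty\Big[(1-2t\cos\beta+t^2)^{-\alpha/2}-t^{-\alpha}\Big]dt .
\end{equation}

\begin{theorem}\label{thm1}
Let $\alpha\in]0,2[$ and $m\ge2$. There is a continuous curve $t\in[0,\infty[\,\mapsto(\Omega(t),D(t))$ of simply connected V-states, normalized by $\max_{\partial D(t)}|x|=1$, which starts at $(\Omega_m^\alpha,\DD)$. For $t>0$ the boundary is real-analytic and has the symmetries of the regular $m$-gon. On it, $|x|$ has $m$ maxima (the tips), $m$ minima (the valleys) and no other critical point. Every sequence $t_k\to\infty$ has a subsequence along which one of the following occurs.
\begin{enumerate}
\item[(A)] \emph{Collapse.} The area of $D(t_k)$ and $\Omega(t_k)$ both tend to zero.
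\item[(B)] \emph{Self-contact.} The patches converge to a non-radial V-state, and the limit of their boundaries touches itself on the axes of symmetry.
\item[(C)] \emph{Singular tips or valleys.} The patches converge to a V-state bounded by a Jordan curve. This curve is $C^1$ away from the tips and valleys, and is singular at all the tips or at all the valleys. If $\alpha<1$, each singular point is a cusp or a corner, and the interior angle of a corner is $\beta_\alpha$ at a tip and $2\pi-\beta_\alpha$ at a valley. If $\alpha\ge1$, the limit is not a Lipschitz domain.
\end{enumerate}
Moreover, if $\alpha<1$, then $\min_{\partial D(t)}|\nabla\Psi|\to0$ as $t\to\infty$.
\end{theorem}

We take as unknown the angle of the normal as a function of arc length. The equation is then semilinear, a single space $H^1$ serves for all $\alpha$, and analytic global bifurcation theory applies. As in \cite{HMW}, loops are excluded by a nodal property, which here comes from the positivity of the kernel on odd functions in a sector. The main work is to control the end of the curve. We obtain an interior gradient estimate by comparing arbitrary deformations with the rotation, a curvature bound by a maximum principle, and, for $\alpha\ge1$, a rigidity statement by sliding. The angle $\beta_\alpha$ is found by blow-up.

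\begin{remarks}
\textbf{1)} Near $t=0$ the curve is, up to dilations, the one of \cite{HH,CCG1}, by the uniqueness part of the Crandall--Rabinowitz theorem. By \cite{GPSY} we have $\Omega(t)>0$.

\textbf{2)} We do not require the boundary to be a polar graph, so an overhang does not stop the curve. For $\alpha<1$ it is the full relative velocity that degenerates, and not only the angular component as in \cite{HMW}.

\textbf{3)} One has $J_\alpha(\beta)\to\cos\beta$ as $\alpha\to0$, and $J_\alpha(\beta)\to-\infty$ as $\alpha\to1$ for $\beta\in]0,\pi]$. Hence $\beta_\alpha$ tends to Overman's angle $\pi/2$ as $\alpha\to0$, and to $0$ as $\alpha\to1$.

\textbf{4)} The natural analogue of the conjecture of \cite{HMW} is that the curve ends at a Lipschitz patch with corners. Theorem \ref{thm1} disproves it for every $\alpha\in[1,2[$ and every $m$. For $\alpha<1$ it identifies the only possible angle, but we do not prove that corners occur. In general we do not decide which of (A), (B), (C) holds for given $\alpha$ and $m$. For $\alpha=0$ and $m=2$, the Kirchhoff ellipses do collapse.
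\end{remarks}

Sections 2 to 4 contain notation, basic identities and tools, and Section 5 gives the complete statement. The curve is constructed in Sections 6 and 7. Section 8 contains the a priori estimates, Section 9 studies the limits, and Section 10 treats the corners.

\section{Notation}
\begin{enumerate}
\item[$\bullet$] The parameters $\alpha$ and $m$ are fixed, and we write $\Omega_k$ for $\Omega_k^\alpha$. The letters $c,C$ denote positive constants that may change from line to line.
\item[$\bullet$] We identify $\RR^2$ with $\mathbb C$, write $x=re^{i\eta}$ and $x^\perp=ix$, and denote the Euclidean product by a dot. The disc of center $0$ and radius $r$ is $B_r$.
\item[$\bullet$] On a smooth boundary, $n$ is the outward normal, $\tau=in$ is the tangent, and $\gamma(s)$ is a positively oriented arc length parametrization. We write $n=e^{i\vartheta}$ and $\kappa=\vartheta'$, and set
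\[
\varphi\triangleq x^\perp\cdot n=-\tfrac12\big(|\gamma|^2\big)' .
\]
\item[$\bullet$] $\Sigma=\{r>0,\ 0<\eta<\pi/m\}$, and $\mathcal G$ is the dihedral group generated by the reflections in the two sides of $\Sigma$. We put $\partial^+D=\partial D\cap\Sigma$.
\item[$\bullet$] $K_\rho(x)=c_\alpha(|x|^2+\rho^2)^{-\alpha/2}$.
\end{enumerate}

\section{Preliminaries on the V-states}
\subsection{Boundary equation}
Let $D$ be smooth. Apply the divergence theorem with $K_\rho$ in place of $K$ and let $\rho\to0$. The derivative of $\Psi$ along $\partial D$ is found to be
\begin{equation}\label{bd}
\partial_s\Psi(x)=-\int_{\partial D}K(x-y)\,\tau(x)\cdot n(y)\,d\sigma(y)+\Omega\,x\cdot\tau(x).
\end{equation}
The integral converges because $\tau(x)\cdot n(y)=O(|x-y|)$. Thus a smooth simply connected domain is a V-state exactly when \eqref{bd} vanishes. By scaling, if $(\Omega,D)$ is a V-state then so is $(\lambda^{-\alpha}\Omega,\lambda D)$.

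For $f\in C^1(\partial D)$ and a smooth vector field $\xi$, define on $\partial D$
\begin{align*}
\mathcal Lf(x)&\triangleq\int_{\partial D}K(x-y)\big(f(y)-f(x)\,n(x)\cdot n(y)\big)d\sigma(y)+\Omega\,x\cdot n(x)\,f(x),\\
E_\xi(x)&\triangleq\int_D\Big[\nabla K(x-y)\cdot\big(\xi(x)-\xi(y)\big)+K(x-y)\dv\xi(y)\Big]dy+\Omega\,x\cdot\xi(x).
\end{align*}
The function $E_\xi$ is the first variation of $\Psi(x)$ when both $D$ and $x$ are moved by $\xi$.

\begin{lemma}\label{lem:id}
Let $D$ be a smooth V-state. Then $\mathcal L(\xi\cdot n)=E_\xi$, and in particular $\mathcal L\varphi=0$. Moreover, for every smooth function $f$ on $\RR^2$,
\begin{equation}\label{weak}
\Omega\int_D\partial_\eta f\,dx=\int_D\!\int_DH_f(x,y)\,dx\,dy,
\end{equation}
where $H_f(x,y)\triangleq\frac12\big(\nabla^\perp f(x)-\nabla^\perp f(y)\big)\cdot\nabla K(x-y)$.
\end{lemma}
\begin{proof}
By the divergence theorem, the integral in $E_\xi(x)$ equals
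\[
\int_{\partial D}K(x-y)\big(\xi(y)-\xi(x)\big)\cdot n(y)\,d\sigma(y).
\]
Split $\xi(x)$ into its normal and tangential parts and use \eqref{bd} for the latter. This gives the first identity, and $E_\xi=0$ for $\xi=x^\perp$. For \eqref{weak}, start from $\int_{\partial D}\Psi\,\nabla^\perp f\cdot n\,d\sigma=0$, apply the divergence theorem with $K_\rho$, symmetrize in $(x,y)$ and let $\rho\to0$.
\end{proof}

Identity \eqref{weak} is the symmetrized weak form of \eqref{E} for a rotating patch. Since $|H_f|\le C|x-y|^{-\alpha}$ on bounded sets, it passes to limits in measure of uniformly bounded sets.

\subsection{Monotone V-states}
Call a function $f$ \emph{$\mathcal G$-odd} if $f(gx)=\det g\,f(x)$ for all $g\in\mathcal G$. If $D$ is $\mathcal G$-invariant and $f$ is $\mathcal G$-odd, then
\[
\int_{\partial D}K(x-y)f(y)\,d\sigma=\int_{\partial^+D}K^-(x,y)f(y)\,d\sigma,\qquad K^-(x,y)\triangleq\sum_{g\in\mathcal G}\det g\;K(x-gy).
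\]

\begin{lemma}\label{lem:ker}
Let $y\in\Sigma$. Then $K^-(\cdot,y)>0$ in $\Sigma$, and its inward normal derivative is positive on both open sides of $\Sigma$.
\end{lemma}
\begin{proof}
We have $K=C\int_0^\infty t^{-\alpha/2}G_t\,dt$, where $G_t$ is the heat kernel of the plane. By the method of images, $\sum_g\det g\,G_t(x-gy)$ is the Dirichlet heat kernel of $\Sigma$. The strong maximum principle and Hopf's lemma give both properties for this kernel, and we integrate in $t$.
\end{proof}

\begin{definition}
A smooth simply connected V-state is \emph{symmetric} if it is $\mathcal G$-invariant and $\partial^+D$ is a single arc joining the side $\eta=0$ to the side $\eta=\pi/m$. It is \emph{monotone} if in addition $\varphi>0$ on $\partial^+D$, and \emph{normalized} if $\max_{\partial D}|x|=1$.
\end{definition}

For a normalized monotone V-state, $|x|$ decreases along $\partial^+D$ from $1$ to some $a\in]0,1[$. Hence
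\[
D\cap\Sigma=\{\eta<\Theta(r)\}\cap\Sigma,
\]
where $\Theta$ is continuous, $\Theta=\pi/m$ on $]0,a]$, $0<\Theta<\pi/m$ on $]a,1[$, and $\Theta=0$ on $[1,\infty[$. The field $K(x-y)(x-y)^\perp$ is divergence free, so
\begin{equation}\label{dpsi}
\partial_\eta\Psi(x)=-\int_{\partial^+D}K^-(x,y)\varphi(y)\,d\sigma(y)<0,\qquad x\in\Sigma\setminus\partial D .
\end{equation}

\begin{lemma}\label{lem:smp}
Let $D$ be a symmetric V-state, not a disc, with $\varphi\ge0$ on $\partial^+D$. Then $D$ is monotone, and $\varphi'\neq0$ at both ends of $\partial^+D$.
\end{lemma}
\begin{proof}
The function $\varphi$ is $\mathcal G$-odd and not identically zero. If $\varphi(x)=0$ at some $x\in\partial^+D$, then $0=\mathcal L\varphi(x)=\int_{\partial^+D}K^-(x,y)\varphi(y)\,d\sigma$, which contradicts Lemma \ref{lem:ker}.

Let $\gamma(0)$ be an end of the arc, so that $\varphi(0)=0$, and suppose that $\varphi'(0)=0$. Write $y=\gamma(s+h)$ in the identity $\mathcal L\varphi(\gamma(s))=0$ and differentiate at $s=0$. This gives
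\[
0=\int\nabla K\big(\gamma(0)-\gamma(h)\big)\cdot\tau(0)\,\varphi(h)\,dh+\int\partial_h\Big[K\big(\gamma(0)-\gamma(h)\big)\varphi(h)\Big]dh,
\]
both integrals being over a period. The second one vanishes because $\varphi(h)=O(h^2)$. The first one equals $\int_{\partial^+D}\tau(0)\cdot\nabla_xK^-(\gamma(0),y)\,\varphi(y)\,d\sigma$. By symmetry $\tau(0)$ is normal to the side of $\Sigma$, so this is not zero by Lemma \ref{lem:ker}.
\end{proof}

\section{Tools}
\subsection{Analytic bifurcation theory}
The next theorem is due to Dancer \cite{D} and to Buffoni and Toland \cite[Theorem 9.1.1]{BT}. We state the compactness hypothesis in the form of \cite[Theorem 6]{CSV}. The local part is the theorem of Crandall and Rabinowitz \cite{CR}.

\begin{theorem}\label{thm:BT}
Let $X$ be a real Banach space, let $\mathcal U\subset\RR\times X$ be an open set containing $\RR\times\{0\}$, and let $G:\mathcal U\to X$ be real-analytic with $G(\lambda,0)=0$. Assume that:
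\begin{enumerate}
\item $\partial_uG$ is Fredholm of index zero at every zero of $G$;
\item $\mathcal U$ is the union of an increasing sequence of bounded closed sets $Q_j$, each of which meets $G^{-1}(0)$ in a compact set;
\item the kernel of $\partial_uG(\lambda_0,0)$ is spanned by $u_0\ne0$, and $\partial_\lambda\partial_uG(\lambda_0,0)u_0$ is not in its range.
\end{enumerate}
Then the zeros near $(\lambda_0,0)$ with $u\ne0$ form an analytic curve $P(t)=(\lambda(t),tu_0+O(t^2))$, $0<|t|<\varepsilon$. If $\lambda'(0)\ne0$ and $\varepsilon$ is small, the half $t\ge0$ extends to a continuous curve $P:[0,\infty[\,\to G^{-1}(0)$, which has an analytic reparametrization near each point and satisfies:
\begin{enumerate}
\item[(a)] either $P$ is periodic, or for each $j$ one has $P(t)\notin Q_j$ for all large $t$;
\item[(b)] if $P(t')=P(t)$ with $0<t<\varepsilon$ and $t'>t$, then $t'-t$ is a period of $P$.
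\end{enumerate}
\end{theorem}

\subsection{Basic integrals}
For $k\ge1$,
\begin{equation}\label{incr}
\Omega_{k+1}-\Omega_k=\frac{\Gamma(2-\alpha)}{2^{1-\alpha}\Gamma^2(1-\frac\alpha2)}\,\frac{\Gamma(k+\frac\alpha2)}{\Gamma(k+2-\frac\alpha2)}>0 .
\end{equation}
For $\alpha<1$ this follows from the evaluation of \eqref{Om} in \cite{HH}, and both sides are analytic in $\alpha\in]0,2[$. If $\alpha<1$, then $\Omega_k$ increases to $\Omega_\infty\triangleq c_\alpha\int_0^{2\pi}(2\sin(h/2))^{-\alpha}\cos h\,dh$, and for the unit disc
\begin{equation}\label{disc}
-\nabla\Psi=(\Omega_\infty-\Omega)\,n\quad\text{on }\partial\DD .
\end{equation}

For $\alpha<1$, the function $J_\alpha$ of \eqref{Ja} is continuous and strictly decreasing on $[0,\pi]$, with $J_\alpha(0)=\frac1{1-\alpha}$ and $J_\alpha(\frac\pi2)<0$. This justifies the definition of $\beta_\alpha$.

Finally, let $D\subset\DD$ be open. Then $\psi_D$ is real-analytic off $\partial D$. Its Laplacian equals $\alpha^2c_\alpha\int_D|x-y|^{-2-\alpha}dy$ outside $\overline D$, and $\Delta\psi_{B_2}-\alpha^2c_\alpha\int_{B_2\setminus D}|x-y|^{-2-\alpha}dy$ in $D$. Consequently, if $D$ is Lipschitz near $x_0\in\partial D$, then as $x\to x_0$,
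\begin{equation}\label{lap}
\Delta\psi_D(x)\to+\infty\ \text{ from outside }\overline D,\qquad \Delta\psi_D(x)\to-\infty\ \text{ from inside }D .
\end{equation}

\section{General statement}
\begin{theorem}\label{thm2}
Let $\alpha\in]0,2[$ and $m\ge2$.
\begin{enumerate}
\item There is a continuous curve $t\in[0,\infty[\,\mapsto(\Omega(t),D(t))$ starting at $(\Omega_m,\DD)$, which has an analytic reparametrization near each point. For $t>0$, $D(t)$ is a normalized monotone V-state with real-analytic boundary. Moreover $\Omega(t)$ is bounded and $\limsup_{t\to\infty}a(t)<1$.
\item If $\alpha<1$, then $\min_{\partial D(t)}|\nabla\Psi|\to0$ as $t\to\infty$.
\item Every sequence $t_k\to\infty$ has a subsequence along which either $|D(t_k)|\to0$ and $\Omega(t_k)\to0$, or the following holds. The quantities $\Omega$ and $a$ converge to $\Omega_*$ and $a_*$, the profiles $\Theta$ converge locally uniformly on $]0,\infty[$ to some $\Theta_*$, and the patches converge in measure to a non-radial V-state $(\Omega_*,D_*)$. The boundaries converge in the Hausdorff distance to a set $Z_*\supset\partial D_*$, which is a $C^1$ curve off the axes of symmetry.
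\item In the second case of \textup{(3)}, say that there is \emph{self-contact} if $a_*=0$, or if $\Theta_*(r)\in\{0,\pi/m\}$ for some $r\in]a_*,1[$. If there is self-contact, or if $\alpha\ge1$, then $D_*$ is not a Lipschitz domain.
\item If there is no self-contact, then $Z_*=\partial D_*$ is a Jordan curve. If in addition $\alpha<1$, then $\nabla\Psi_*$ vanishes at the tip $1$ or at the valley $a_*e^{i\pi/m}$. At a tip where it vanishes, $D_*$ has either density $0$ (a cusp) or a corner of angle $\beta_\alpha$. At a valley where it vanishes, the same holds for the complement of $D_*$.
\end{enumerate}
\end{theorem}

Here $\Psi_*$ is the function \eqref{Psi} associated with $(\Omega_*,D_*)$. When $\alpha<1$ it is of class $C^1$, so the Jordan curve in (5) is $C^1$ wherever $\nabla\Psi_*\ne0$. Thus Theorem \ref{thm1} follows from Theorem \ref{thm2}.

\medskip
\noindent{\bf$\bullet$ Outline of the proof.} We first check the hypotheses of Theorem \ref{thm:BT} and show that monotonicity persists, so that the curve leaves every $Q_j$. We then show that a uniform Lipschitz bound when $\alpha\ge1$, or a lower bound on $|\nabla\Psi|$ when $\alpha<1$, would keep it in some $Q_j$. It remains to identify the limits.

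\section{Regularity of the functional $F$}
Let $H$ be the space of real $\frac{2\pi}m$-periodic functions of class $H^1$, and let $X$ be its subspace of odd functions. To $u\in H$ we associate
\[
\vartheta(s)=s+u(s),\qquad n=e^{i\vartheta},\qquad \tau=in .
\]
Since $m\ge2$, $\tau$ has zero mean on $\RR/2\pi\ZZ$. Let $\gamma$ be its primitive with zero mean. For $|h|\le\pi$ put
\begin{equation}\label{q}
q(s,h)\triangleq\int_0^1\!\!\int_0^1\cos\big(\vartheta(s+b_1h)-\vartheta(s+b_2h)\big)db_1\,db_2=\frac{|\gamma(s+h)-\gamma(s)|^2}{h^2}.
\end{equation}
The closed curve $\gamma$ is simple exactly when $\min q>0$. In this case it is positively oriented, because its tangent turns by $2\pi$, and it bounds a domain $D$. With $d_h(s)=\vartheta(s)-\vartheta(s+h)$, the right side of \eqref{bd} is
\[
F(\Omega,u)\triangleq c_\alpha\int_{-\pi}^\pi|h|^{-\alpha}q^{-\alpha/2}\sin d_h\,dh+\Omega\,\gamma\cdot\tau .
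\]
For $\alpha<1$ we have $F=-\tau\cdot V$, where
\[
V(\Omega,u)\triangleq c_\alpha\int_{-\pi}^\pi|h|^{-\alpha}q^{-\alpha/2}\,n(\cdot+h)\,dh-\Omega\gamma=-\nabla\Psi\circ\gamma .
\]
Let $Q_j\subset\RR\times H$ be the set where $|\Omega|+\|u\|_{H^1}\le j$, $q\ge1/j$ and, if $\alpha<1$, $n\cdot V\ge1/j$. Put $\mathcal U=\bigcup_jQ_j$.

Suppose that $u\in X$ and $\min q>0$. Then $\gamma(-s)=\overline{\gamma(s)}$ and $\gamma(s+\frac{2\pi}m)=e^{2i\pi/m}\gamma(s)$. By injectivity, $\gamma$ does not vanish, and it meets the axes of symmetry only for $s\in\frac\pi m\ZZ$. The rotation has a fixed point in $\overline D$, so $0\in D$. As $n(0)=1$, the point $\gamma(0)$ is the right end of the interval $D\cap\RR$, and therefore $\partial^+D=\gamma(]0,\frac\pi m[)$. Hence smooth odd zeros of $F$ give symmetric V-states.

Define
\[
Au\triangleq c_\alpha\int_{-\pi}^\pi|h|^{-\alpha}\big(u-u(\cdot+h)\big)dh,\qquad \mathcal F\triangleq(1+A)^{-1}F .
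\]
The operator $A$ is the Fourier multiplier with symbol $c_\alpha\int_{-\pi}^\pi|h|^{-\alpha}(1-\cos kh)\,dh\ge0$. This symbol is bounded if $\alpha<1$ and tends to infinity if $\alpha\ge1$.

\begin{proposition}\label{prop:F}
The set $\mathcal U$ is open, and $\mathcal F:\mathcal U\to H$ is real-analytic and preserves oddness. The derivative $\partial_u\mathcal F$ is Fredholm of index zero on $H$, and also on $X$ when $u\in X$. The zeros of $\mathcal F$ in each $Q_j$ form a compact set.
\end{proposition}
\begin{proof}
Since $h|h|^{-\alpha}$ is odd and integrable,
\[
F=Au+R(u)+\Omega\,\gamma\cdot\tau,\qquad R(u)=c_\alpha\int_{-\pi}^\pi|h|^{-\alpha}\big(q^{-\alpha/2}\sin d_h-d_h\big)dh .
\]
Let $u$ range over a bounded subset of the complexification of $H$ on which $\operatorname{Re}q\ge c$, with $q$ defined by the integral in \eqref{q}. The embedding $H^1\subset C^{1/2}$ gives
\[
\|d_h\|_{L^\infty}\le C|h|^{1/2},\quad\|\partial_sd_h\|_{L^2}\le C,\quad\|q-1\|_{L^\infty}\le C|h|,\quad\|\partial_sq\|_{L^2}\le C|h|^{1/2}.
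\]
Hence $\|q^{-\alpha/2}\sin d_h-d_h\|_{H^1}\le C|h|$. As $\alpha<2$, $R$ is a uniformly convergent integral of holomorphic maps with values in $H^1$. It is therefore analytic, and bounded on each $Q_j$. The same holds for $V$ when $\alpha<1$. This proves analyticity and the openness of $\mathcal U$. Oddness is preserved, as one sees by changing $(s,h)$ into $(-s,-h)$.

If $\alpha\ge1$, then $\mathcal F=u+(1+A)^{-1}(R(u)-u+\Omega\,\gamma\cdot\tau)$ and $(1+A)^{-1}$ is compact. The remaining claims follow.

Let $\alpha<1$, so that $1+A$ is an isomorphism. On $Q_j$, the part $|h|<\delta$ of the integral defining $V$ has $H^1$ norm at most $C\delta^{1-\alpha}$. The other part is
\[
\int_{s+\delta}^{s+2\pi-\delta}K\big(\gamma(s)-\gamma(s')\big)n(s')\,ds',
\]
and it depends continuously in $C^1$ on $u\in C^0$. Since $H^1$ embeds compactly in $C^0$, the map $V$ is compact on $Q_j$. So its derivative is a compact operator. Now
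\[
\partial_uF\,v=(n\cdot V)\,v-\tau\cdot\partial_uV\,v,
\]
and $n\cdot V$ is a positive element of $H$, even when $u$ is odd. This gives the Fredholm property. At a zero of $F$ we have $n=V/|V|$, which gives compactness.
\end{proof}

Regularity follows from the parameter trick of Angenent \cite{An}.

\begin{proposition}\label{prop:an}
If $(\Omega_0,u_0)\in\mathcal U$ is a zero of $F$, then $u_0$ is real-analytic. For all zeros $(\Omega,u)$ near $(\Omega_0,u_0)$, the derivative $u'$ is given by an analytic map of $(\Omega,u)$ with values in $H$.
\end{proposition}
\begin{proof}
Let $T=\partial_u\mathcal F(\Omega_0,u_0)$, acting on $H$. Let $\Pi_N$ be the projection on the frequencies $|k|\le N$, with $N$ so large that $\Pi_N$ is injective on the kernel of $T$. Then $T$ is an isomorphism from $\ker\Pi_N$ onto a closed subspace of finite codimension. Compose $\mathcal F$ with a projection onto this subspace and apply the analytic implicit function theorem. All zeros near $(\Omega_0,u_0)$ then satisfy $u=Y(\Omega,\Pi_Nu)$, with $Y$ analytic and $H$-valued.

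Replacing $u$ by $u(\cdot+t)$ only rotates and reparametrizes the curve, so it preserves the zeros. Thus $u(\cdot+t)=Y(\Omega,\Pi_Nu(\cdot+t))$ for small $t$. The right side is analytic in $t$, because $\Pi_Nu$ is a trigonometric polynomial. Hence $u$ is analytic, and $u'=\partial_2Y(\Omega,\Pi_Nu)(\Pi_Nu)'$.
\end{proof}

In particular $\varphi$ depends continuously in $C^1$ on the zero $(\Omega,u)$.

\section{Spectral study and global curve}
\subsection{The local curve}
We have $F(\Omega,0)=0$. Let $k$ be a positive multiple of $m$ and perturb $u=0$ in the direction $\sin ks$. The variation $(f+ig)e^{is}$ of $\gamma$ satisfies $g'=-f$ and $f'-g=-\sin ks$, so that $f=\frac{k}{k^2-1}\cos ks$. By Lemma \ref{lem:id}, the variation of $\Psi\circ\gamma$ is $\mathcal Lf$. On the unit circle, $\mathcal L\cos ks=(\Omega-\Omega_k)\cos ks$ by \eqref{Om}. Differentiating in $s$, we get
\[
\partial_uF(\Omega,0)\sin ks=\frac{k^2}{k^2-1}\,(\Omega_k-\Omega)\sin ks .
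\]
Note that $(\Omega_m,0)\in\mathcal U$ by \eqref{disc}. By \eqref{incr}, the kernel of $\partial_u\mathcal F(\Omega_m,0)$ in $X$ is spanned by $\sin ms$. The range contains no function with a nonzero coefficient on $\sin ms$, so the transversality condition holds.

The Crandall--Rabinowitz theorem gives a local curve with $u=t\sin ms+O(t^2)$. By Proposition \ref{prop:an} this expansion holds in $H^2$, and so
\begin{equation}\label{loc}
\varphi=t\,\frac{m^2}{m^2-1}\sin ms+O(t^2)\quad\text{in }C^1 .
\end{equation}
For small $t\neq0$, the corresponding V-state is therefore monotone if and only if $t>0$.

\subsection{The angular velocity}
\begin{lemma}\label{lem:Om}
The angular velocities of all normalized monotone V-states are bounded by a constant depending only on $\alpha$ and $m$. Along any sequence of such V-states with $a\to1$, one has $\Omega\to\Omega_m$.
\end{lemma}
\begin{proof}
Comparing $\Psi$ at a tip and at a valley gives
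\begin{equation}\label{tv}
\tfrac12\Omega(1-a^2)=\psi_D(ae^{i\pi/m})-\psi_D(1).
\end{equation}
As $\psi_D$ is uniformly bounded, it suffices to prove the second claim.

Let $D^\circ$ be the radial set $\{\Theta(r)>\frac\pi{2m}\}$ and let $e=\one_D-\one_{D^\circ}$. Then $e$ is supported in $\{a\le r\le1\}$. Integrating on each circle, we see that
\[
e\cos m\eta\ge0,\qquad 0<\int|e|\,dx\le\frac\pi2\int e\cos m\eta\,dx .
\]
Use \eqref{weak} with $f=r^m\sin m\eta$. The kernel $H_f$ is symmetric and changes sign under the rotation of angle $\pi/m$. So its integral over $D^\circ\times D^\circ$ is zero, and
\[
m\Omega\int e\,r^m\cos m\eta\,dx=\int e(x)\Big(\int H_f(x,y)(\one_D+\one_{D^\circ})(y)\,dy\Big)dx .
\]
As $a\to1$, the inner integral converges uniformly on $\overline\DD$ to the continuous function $2\int_\DD H_f(x,y)\,dy$. By equivariance under rotations and reflections, this function has the form $g(r)\cos m\eta$. Dividing by $\int e\cos m\eta\,dx$, we obtain $\Omega\to g(1)/m$. This limit does not depend on the sequence, and the local curve shows that it equals $\Omega_m$.
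\end{proof}

\subsection{Continuation}
\begin{proposition}\label{prop:glob}
The half $t\ge0$ of the local curve extends to a continuous curve $P:[0,\infty[\,\to\mathcal U\cap(\RR\times X)$ of zeros of $F$, which has an analytic reparametrization near each point. For every $t>0$ the V-state is monotone, and for each $j$ one has $P(t)\notin Q_j$ for all large $t$.
\end{proposition}
\begin{proof}
To match the form of Theorem \ref{thm:BT} we change the parameter. Let $\ell(u)$ be the coefficient of $\sin ms$ in $u$. Put $\lambda=\Omega+\epsilon\,\ell(u)$ if $\alpha\ge1$, and $\lambda=-\log\int_0^{2\pi}n\cdot V\,ds+\epsilon\,\ell(u)$ if $\alpha<1$. The last integral is an affine function of $\Omega$ with slope $-2|D|$. So in both cases $(\Omega,u)\mapsto(\lambda,u)$ is an analytic change of variables, and by \eqref{disc} the image of $\mathcal U$ contains $\RR\times\{0\}$. One of the choices $\epsilon\in\{0,1\}$ gives $\lambda'(0)\ne0$. By Proposition \ref{prop:F}, Theorem \ref{thm:BT} applies and produces $P$.

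Let $]0,t_0[$ be the largest interval on which the V-states are monotone, and suppose that $t_0<\infty$. At $t_0$ we have $\varphi\ge0$ on $]0,\frac\pi m[$. If the V-state is not a disc, Lemma \ref{lem:smp} and the continuity of $\varphi$ in $C^1$ show that monotonicity persists beyond $t_0$, which is impossible. So $u=0$ at $t_0$, and $P(t_0)=(\Omega_m,0)$ by Lemma \ref{lem:Om}.

By local uniqueness and \eqref{loc}, for $t'<t_0$ close to $t_0$ we have $P(t')=P(t)$ with a small $t\in]0,t'[$. By property (b), $P(t'-t)=P(0)$. This is absurd, since $0<t'-t<t_0$. Hence $t_0=\infty$. In particular $P$ is not periodic, and property (a) gives the last claim.
\end{proof}

We define $(\Omega(t),D(t))$ by dilating the V-state $P(t)$ so that it is normalized.

\section{A priori estimates}
In this section all V-states are normalized and monotone. By Lemma \ref{lem:Om}, their angular velocities are bounded, and so $|E_\xi|\le C\|\xi\|_{C^1}$.

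\subsection{Estimates away from the axes}
\begin{lemma}\label{lem:int}
Let $\zeta_1,\zeta_2\in C_c^\infty(\Sigma)$ be nonnegative. There is a constant $C$, independent of the V-state, such that
\[
\zeta_1\int_D\partial_\eta\zeta_2\,dx\le C\varphi\quad\text{on }\partial^+D,\qquad\qquad\int_{\partial^+D}\zeta_1^2\,d\sigma\le C .
\]
\end{lemma}
\begin{proof}
Put $\mu=\int_D\partial_\eta\zeta_2\,dx=\int_{\partial^+D}\zeta_2\varphi\,d\sigma$. Let $e$ be one of the four unit coordinate vectors $\pm e_1,\pm e_2$. Extend the field $\xi=\zeta_1e$ from $\Sigma$ to the plane by $\xi(gx)=\det g\;g\xi(x)$, so that $\xi\cdot n$ is $\mathcal G$-odd.

Let $M=\max_{\partial^+D}(\xi\cdot n)/\varphi$ and suppose that $M>0$. Then $f=M\varphi-\xi\cdot n$ is nonnegative on $\partial^+D$ and vanishes at a point $x$ of the support of $\zeta_1$. By Lemma \ref{lem:id},
\[
\int_{\partial^+D}K^-(x,y)f(y)\,d\sigma=\mathcal Lf(x)=-E_\xi(x)\le C .
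\]
By Lemma \ref{lem:ker} we have $K^-(x,y)\ge c\,\zeta_2(y)$ for such $x$. Therefore
\[
M\mu\le C+\int_{\partial^+D}\zeta_2\,\xi\cdot n\,d\sigma=C+\int_D\dv(\zeta_2\xi)\,dx\le C .
\]
Thus $\mu\,\zeta_1\,e\cdot n\le C\varphi$ for the four choices of $e$, which is the first inequality. Now take $\zeta_2=\zeta_1$, multiply it by $\zeta_1$ and integrate. We get $\mu\int\zeta_1^2\,d\sigma\le C\mu$. This is the second inequality, which is trivial when $\mu=0$.
\end{proof}

\subsection{From Lipschitz bounds to curvature bounds}
The second part of the next lemma uses the barrier argument of Silvestre \cite{S}; compare \cite{KM} for kernels of order zero.

\begin{lemma}\label{lem:osc}
Let $x_0=\gamma(0)\in\partial D$. Suppose that $n\cdot e\ge c_0>0$ on $\partial D\cap\{|x-x_0|\le\rho\}$ for some unit vector $e$. Then
\[
|\gamma(s)-\gamma(t)|\ge c_0|s-t|\ \text{ on }[-\rho,\rho],\qquad \partial D\cap\{|x-x_0|<c_0\rho\}\subset\gamma([-\rho,\rho]).
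\]
If $\alpha\ge1$, then $\vartheta$ has a modulus of continuity at $0$ that depends only on $\alpha,m,c_0,\rho$.
\end{lemma}
\begin{proof}
On $[-\rho,\rho]$ the curve stays in the disc and $\tau\cdot e^\perp\ge c_0$. This gives the first inequality, and shows that every line parallel to $e$ at distance less than $c_0\rho$ from $x_0$ meets this arc. Inside the disc such a line can only cross $\partial D$ outwards, so it crosses once. This proves the inclusion.

Let $\alpha\ge1$, $r_0\le c_0\rho/4$ and $I=[-r_0,r_0]$. On $I$, the oscillation $\omega$ of $\vartheta$ is at most $2\arccos c_0<\pi$. We claim that for $|s|\le r_0/2$,
\begin{equation}\label{nl}
\Big|\int_Ik(s,t)\big(\vartheta(s)-\vartheta(t)\big)dt\Big|\le C(r_0),\qquad c\le|s-t|^{\alpha}k(s,t)\le C,
\end{equation}
where $k(s,t)=K(\gamma(s)-\gamma(t))\frac{\sin(\vartheta(s)-\vartheta(t))}{\vartheta(s)-\vartheta(t)}$. To see this, insert in \eqref{bd} a smooth cutoff $\zeta$ supported in $\{|y-x_0|<c_0\rho\}$ and equal to $1$ on the disc of half that radius. The term with $1-\zeta$ is bounded by the divergence theorem. The term with $\zeta$, taken outside $\gamma(I)$, is bounded by the first part of the lemma.

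Let $0<r\le r_0/2$ and $\Lambda=\int_r^{r_0}t^{-\alpha}dt$. After replacing $\vartheta$ by $-\vartheta$ in \eqref{nl} if necessary, the set
\[
Z=\big\{r\le|t|\le r_0:\ \vartheta(t)\le\sup\nolimits_I\vartheta-\omega/2\big\}
\]
satisfies $\int_Z|t|^{-\alpha}dt\ge\Lambda$. Let $b(t)=(1-|t|/r)_+$ and $\varepsilon\in]0,1[$. Suppose that $\vartheta>\sup_I\vartheta-\varepsilon\omega/2$ somewhere in $[-\frac r2,\frac r2]$. Then $g=\vartheta+\varepsilon\omega b$ attains its maximum over $I$ at a point $|s|<r$, and $g(s)>\sup_I\vartheta$. For $t\in Z$ we have $g(s)-g(t)\ge\omega/2$ and $|s-t|\le2|t|$. Also, since $\alpha\ge1$,
\[
\int_Ik(s,t)|b(s)-b(t)|\,dt\le C\Big(r^{1-\alpha}+\int_r^{2r_0}t^{-\alpha}dt\Big)\le C_1\Lambda .
\]
So \eqref{nl} gives $(c_1-C_1\varepsilon)\,\omega\Lambda\le C(r_0)$, with $c_1,C_1$ independent of $r$ and $r_0$. Fix $\varepsilon<c_1/(2C_1)$. In all cases we obtain
\[
\osc_{[-r/2,r/2]}\vartheta\le\max\Big\{\big(1-\tfrac\varepsilon2\big)\osc_{[-r_0,r_0]}\vartheta,\ \frac{C(r_0)}{\Lambda}\Big\}.
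\]
Since $\Lambda\to\infty$ as $r\to0$, iterating this inequality gives the modulus of continuity.
\end{proof}

\begin{proposition}\label{prop:comp}
Let $D_k$ be a sequence of V-states. If $\alpha<1$, assume that $-\partial_n\Psi_k\ge c$ on $\partial D_k$. If $\alpha\ge1$, assume that $\xi\cdot n\ge c$ on $\partial D_k$ for a fixed smooth field $\xi$. Then, along a subsequence and after dilation to length $2\pi$, the corresponding pairs $(\Omega,u)$ lie in a fixed $Q_j$.
\end{proposition}
\begin{proof}
If $\alpha<1$, the fields $\nabla\Psi_k$ are bounded in $C^{1-\alpha}(\overline\DD)$ and $n=-\nabla\Psi_k/|\nabla\Psi_k|$. So the normals are equicontinuous. Along a subsequence $-\nabla\Psi_k$ converges uniformly, and a smooth approximation $\xi$ of the limit satisfies $\xi\cdot n\ge c/2$.

In both cases the length $L$ of $\partial D_k$ satisfies $2\le L\le C\int_{D_k}\dv\xi\,dx\le C$. Lemma \ref{lem:osc} applies at every boundary point with uniform constants. Hence $q\ge c$ for $|h|\le L/2$, and the angles $\vartheta$ are equicontinuous. It remains to bound the curvature. We drop the index $k$.

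Let $\delta$ be such that $\vartheta$ oscillates by at most $\omega$ on intervals of length $\delta$, where $\omega$ is a small constant chosen below. The boundary equation reads $N=\tau\cdot V_\delta$, where
\[
N=c_\alpha\int_{-\delta}^\delta|h|^{-\alpha}q^{-\alpha/2}\sin d_h\,dh,\qquad V_\delta(s)=\int_{s+\delta}^{s+L-\delta}K\big(\gamma(s)-\gamma(s')\big)n(s')\,ds'-\Omega\gamma(s).
\]
We have $|V_\delta'|\le C(\delta)$. Moreover $n\cdot V_\delta\ge c$ for a suitably small fixed $\delta$. Indeed, if $\alpha<1$ then $V_\delta=-\nabla\Psi+O(\delta^{1-\alpha})$. If $\alpha\ge1$, then $n\cdot V_\delta\ge c\int_\delta^{\delta_0}h^{-\alpha}dh-C(\delta_0)$ for a fixed small $\delta_0$. Differentiating the equation gives
\begin{equation}\label{curv}
N'+\kappa\,n\cdot V_\delta=\tau\cdot V_\delta' .
\end{equation}

Let $s_0$ be a maximum point of $|\kappa|$, and let $\epsilon$ be the sign of $\kappa(s_0)$. Put
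\[
g(h)=\epsilon\big(\kappa(s_0)-\kappa(s_0+h)\big)\ge0,\qquad \bar g(h)=\int_0^1g(bh)\,db .
\]
By \eqref{q}, $\cos\omega\le q\le1$ and $|\partial_sq(s_0,h)|\le2\omega\bar g(h)$ for $|h|\le\delta$. Therefore
\[
\epsilon N'(s_0)\ge c_\alpha\int_{-\delta}^\delta|h|^{-\alpha}\big(\tfrac12g(h)-C\omega^2\bar g(h)\big)dh .
\]
Fubini's theorem gives $\int_{-\delta}^\delta|h|^{-\alpha}\bar g\,dh\le\frac1\alpha\int_{-\delta}^\delta|h|^{-\alpha}g\,dh$. So $\epsilon N'(s_0)\ge0$ if $\omega$ is small in terms of $\alpha$. Now \eqref{curv} yields $|\kappa(s_0)|\le C$.
\end{proof}

\subsection{Lipschitz limits when $\alpha\ge1$}
We use a version of the sliding method \cite{BN}, with a flow in place of translations.

\begin{proposition}\label{prop:slide}
Let $\alpha\ge1$. Suppose that $D_k\to D_*$ in measure and $\partial D_k\to\partial D_*$ in the Hausdorff distance, where $D_*$ is a Lipschitz open set. Then there is a smooth field $\xi_0$ such that $\xi_0\cdot n\ge c$ on $\partial D_k$ for all large $k$.
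\end{proposition}
\begin{proof}
A partition of unity gives a smooth field $\xi_0$ and $c_0>0$ such that $\xi_0\cdot n\ge2c_0$ almost everywhere on $\partial D_*$. Let $\xi$ be one of the four fields $\xi_0\pm c_0e_1$, $\xi_0\pm c_0e_2$, cut off far from $\overline\DD$. It suffices to prove that $\xi\cdot n\ge0$ on $\partial D_k$ for large $k$, since then $\xi_0\cdot n\ge c_0/\sqrt2$.

Let $\Phi_t$ be the flow of $\xi$. As $\xi\cdot n\ge c_0$ on $\partial D_*$, we have $\Phi_{-t}(\overline{D_*})\subset D_*$ for $t>0$. By the assumed convergence,
\[
t_k\triangleq\inf\big\{t>0:\ \Phi_{-t'}(\overline{D_k})\subset D_k\text{ for all }t'\in[t,1]\big\}\longrightarrow0 .
\]
If $t_k=0$, then $\xi\cdot n\ge0$ on $\partial D_k$. Suppose that $t_k>0$ along a subsequence. Then $D_k'=\Phi_{-t_k}(D_k)$ is contained in $D_k$, and there is $x_k\in\partial D_k$ such that $x_k'=\Phi_{t_k}(x_k)\in\partial D_k$. We may assume that $x_k\to x_*\in\partial D_*$.

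Since $\Psi_k(x_k)=\Psi_k(x_k')$, we have $\psi_{D_k}(x_k)-\psi_{D_k}(x_k')=O(t_k)$. The change of variables $\Phi_{t_k}$ multiplies distances and areas by $1+O(t_k)$, so $\psi_{D_k}(x_k')=(1+O(t_k))\,\psi_{D_k'}(x_k)$. Hence, for every $\rho>0$ and with $C$ independent of $\rho$,
\[
Ct_k\ge\int_{D_k\setminus D_k'}K_\rho(x_k-y)\,dy=t_k\int_{D_k}\dv_y\big(K_\rho(x_k-y)\xi(y)\big)dy+O_\rho(t_k^2).
\]
Divide by $t_k$ and let $k\to\infty$. We find $c_0\int_{\partial D_*}K_\rho(x_*-y)\,d\sigma(y)\le C$. Since $\alpha\ge1$, the left side tends to infinity as $\rho\to0$, a contradiction.
\end{proof}

\section{Limiting V-states}
We now prove parts (1) to (4) of Theorem \ref{thm2}. Let $t_k\to\infty$ and $D_k=D(t_k)$. By Proposition \ref{prop:glob}, \emph{no subsequence satisfies the hypothesis of Proposition \ref{prop:comp}}. When $\alpha<1$ we have $-\partial_n\Psi=|\nabla\Psi|$ on the boundary, by the definition of $\mathcal U$. This proves part (2).

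\medskip
\noindent{\bf Step 1: extraction.} By Lemma \ref{lem:int}, the perimeters are locally bounded off the axes. After extraction, $\one_{D_k}$ therefore converges in $L^1$ to the indicator function of a set of locally finite perimeter off the axes. Let $D_*$ be the set of points near which this limit equals $1$ almost everywhere. We may also assume that $\Omega(t_k)\to\Omega_*$, that $a(t_k)\to a_*$, and that $\partial D_k\to Z_*$ in the Hausdorff distance.

The potentials converge uniformly, and in $C^1$ if $\alpha<1$. Their limit is the potential of the limit set, and $\Psi_*$ equals a constant $c_*$ on $Z_*$. We have $\partial D_*\subset Z_*$, and $Z_*$ meets every circle of radius $r\in[a_*,1]$. By \eqref{dpsi}, $\Psi_*$ is nonincreasing in $\eta$ on $\Sigma$.

\medskip
\noindent{\bf Step 2: $a_*<1$.} Otherwise $D_*=\DD$, $Z_*=\partial\DD$, and $\Omega_*=\Omega_m$ by Lemma \ref{lem:Om}. If $\alpha<1$, then \eqref{disc} contradicts part (2). If $\alpha\ge1$, then Proposition \ref{prop:slide} provides the hypothesis of Proposition \ref{prop:comp}, which is again a contradiction. Together with Propositions \ref{prop:an} and \ref{prop:glob} and Lemma \ref{lem:Om}, this proves part (1).

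\medskip
\noindent{\bf Step 3: radial limits.} Suppose that the limit set is radial. Away from the origin it is then a locally finite union of annuli, and $\Psi_*=c_*$ on the whole annulus $\{a_*\le r\le1\}$. If it has positive area, then $\partial D_*$ contains a circle of positive radius $r_0\in[a_*,1]$. On at least one side of this circle we have $\Delta\psi_{D_*}=-2\Omega_*$, which contradicts \eqref{lap}. Hence $|D_k|\to0$. It follows that $a_*=0$ and $\psi_{D_k}\to0$ uniformly, so $\Omega_*=0$ by \eqref{tv}. This is the first case of part (3).

\medskip
\noindent{\bf Step 4: non-radial limits.} Suppose that the limit set is not radial. Then there is a nonnegative $\zeta_2\in C_c^\infty(\Sigma)$ with $\int_{D_k}\partial_\eta\zeta_2\,dx\ge c$ for large $k$. By Lemma \ref{lem:int}, $\varphi\ge c$ on the part of $\partial D_k$ that lies in any given compact subset of $\Sigma$. On this part $|\Theta_k'|\le1/\varphi\le C$.

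Thus, for every $\varepsilon>0$, the truncation of $\Theta_k$ at the levels $\varepsilon$ and $\frac\pi m-\varepsilon$ is uniformly Lipschitz on $[\varepsilon,\infty[$. After extraction, $\Theta_k\to\Theta_*$ locally uniformly on $]0,\infty[$. The limit set is $D_*$ up to a null set, and $Z_*$ is the closure of
\[
\big\{re^{i(\pm\Theta_*(r)+2\pi j/m)}:\ a_*<r<1,\ j\in\ZZ\big\}.
\]
The set $D_*$ is a V-state, and it satisfies \eqref{weak}.

If $\alpha\ge1$, Lemma \ref{lem:osc} applies with uniform constants near each $x\in Z_*\cap\Sigma$, with $e=x^\perp/|x|$. So $Z_*\cap\Sigma$ is $C^1$. If $\alpha<1$, then \eqref{dpsi} holds on all of $\Sigma$ and passes to the limit in the form
\begin{equation}\label{strict}
\partial_\eta\Psi_*<0\quad\text{in }\Sigma,
\end{equation}
and the implicit function theorem gives the same conclusion. This completes part (3).

\medskip
\noindent{\bf Step 5: Lipschitz limits.} Suppose that $D_*$ is Lipschitz. We first show that $\Theta_*$ is not identically $0$ or $\pi/m$ on any subinterval of $]a_*,1[$.

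If $\Theta_*=0$ on such an interval, then $\Psi_*=c_*$ on a segment of the positive real axis lying outside $\overline{D_*}$. By analyticity, this remains true on the maximal such segment, and one end of that segment lies on $\partial D_*$. Along it, $\Delta\Psi_*=r^{-2}\partial_\eta^2\Psi_*\le0$, because $\Psi_*$ is maximal at $\eta=0$ on each circle. This contradicts \eqref{lap}. If $\Theta_*=\pi/m$ on an interval, we argue in the same way on a segment of the ray $\eta=\pi/m$ inside $D_*$, where $\Delta\Psi_*\ge0$.

It follows that the points off the axes are dense in $Z_*$, and so $Z_*=\partial D_*$. At a point of self-contact, at least four distinct germs of arcs would issue from one point of $\partial D_*$. This is impossible for a Lipschitz boundary. If $\alpha\ge1$, Proposition \ref{prop:slide} now applies and provides the hypothesis of Proposition \ref{prop:comp}, a contradiction. This proves part (4).

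\section{Corners when $\alpha<1$}
It remains to prove part (5). Assume that there is no self-contact. By Step 4, $Z_*=\partial D_*$ is then a Jordan curve which meets the axes only at the tips and the valleys. Let $\alpha<1$. By part (2), $\nabla\Psi_*$ vanishes at some $x_0\in\partial D_*$, and by \eqref{strict} this point is a tip or a valley. We study any such point, and set $p=2-\alpha\in]1,2[$.

\subsection{Homogeneity of the blow-up limits}
We use the extension of Caffarelli and Silvestre \cite{CS} and a monotonicity formula of Weiss type \cite{W}. Formulas of this kind appear in \cite{AS} and, for travelling gSQG patches, in \cite{BXX}, where the integral \eqref{Ja} also occurs. We include the computation. For $z\ge0$ let
\[
W(x,z)=\int_{D_*}K_z(x-y)\,dy+\Omega_*\Big(\frac{|x|^2}2-\frac{z^2}\alpha\Big)-c_*,\qquad w=z^{\alpha-1}.
\]
Then $\dv(w\nabla W)=0$ for $z>0$. As $z\to0$, $-w\,\partial_zW\to b\,\one_{D_*}$ boundedly and almost everywhere, where $b=2\pi c_\alpha$. Also $W(\cdot,0)=0$ on $\partial D_*$.

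Put $Y=(x-x_0,z)$. The gradient $\nabla_xW$ is locally of class $C^{1-\alpha}$ and vanishes at $Y=0$, and $|\partial_zW|\le Cz^{1-\alpha}$ for $z\le1$. Hence
\begin{equation}\label{growth}
|W|\le C|Y|^p,\qquad|\nabla W|\le C|Y|^{p-1}\qquad\text{for }|Y|\le1 .
\end{equation}
Let $S_\rho=\{|Y|=\rho,\ z>0\}$, with outward normal $\nu$, and define
\[
I(\rho)=\int_{|Y|<\rho,\,z>0}w|\nabla W|^2,\qquad J(\rho)=b\int_{D_*\cap\{|x-x_0|<\rho\}}W(x,0)\,dx .
\]
Integrate the identities
\[
\dv(wW\nabla W)=w|\nabla W|^2,\qquad \dv\Big(w\big[2(Y\cdot\nabla W)\nabla W-|\nabla W|^2Y\big]\Big)=-\alpha w|\nabla W|^2
\]
over $\{|Y|<\rho,\ z>\varepsilon\}$ and let $\varepsilon\to0$. Since $W(\cdot,0)$ vanishes on $\partial D_*$, the function $\one_{D_*}W(\cdot,0)$ is Lipschitz with gradient $\one_{D_*}\nabla_xW$. We obtain
\[
I-J=\int_{S_\rho}wW\partial_\nu W,\qquad \rho(I-2J)'=\alpha I-4J+2\rho\int_{S_\rho}w(\partial_\nu W)^2 .
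\]
Consequently the function $M(\rho)=\rho^{-p-2}(I-2J)-p\,\rho^{-p-3}\int_{S_\rho}wW^2$ satisfies
\[
M'(\rho)=2\rho^{-p-4}\int_{S_\rho}w\,(Y\cdot\nabla W-pW)^2 .
\]
By \eqref{growth}, $M$ is bounded, so the right side is integrable near $\rho=0$. It follows that every locally uniform limit of $\rho^{-p}W(x_0+\rho y,\rho z)$ as $\rho\to0$ is homogeneous of degree $p$.

\subsection{Classification}
Let $D^\sharp=D_*$ if $x_0$ is a tip, and let $D^\sharp$ be the complement of $\overline{D_*}$ if $x_0$ is a valley. Choose orthonormal coordinates $y$ at $x_0$ in which the $y_1$-axis is radial and points into the annulus $\{a_*<r<1\}$. Along a subsequence of any sequence $\rho\to0$, the functions $\one_{D^\sharp}(x_0+\rho y)$ converge weak-$*$ to some $\chi$, and the rescalings of $W$ converge locally uniformly.

The function $\chi$ is recovered from the limit of the rescalings through the boundary value of $w\,\partial_zW$, so it is homogeneous of degree zero. It vanishes for $y_1<0$. It is even in $y_2$ and nonincreasing in $|y_2|$, because $D_*$ has the corresponding property in the variable $\eta$.

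Subtract from $\Psi_*$ its Taylor polynomial of order one at $x_0$, which is the constant $c_*$. With the sign $+$ at a tip and $-$ at a valley, we get the locally uniform limit
\begin{equation}\label{w0}
\pm\rho^{-p}\big(\Psi_*(x_0+\rho x)-c_*\big)\longrightarrow U(x)=\int_{\RR^2}\chi(y)\big[K(x-y)-K(y)+x\cdot\nabla K(y)\big]dy .
\end{equation}
Here we used that the bracket is integrable in $y$ and has integral zero. Indeed, it equals $p^{-1}\dv_y[\Phi(y-x)-\Phi(y)+(x\cdot\nabla)\Phi(y)]$ with $\Phi(y)=K(y)y$, and this field has no flux at $0$, at $x$ or at infinity. The same identity shows that when $\chi$ is the indicator function of a sector $S$ with vertex $0$,
\begin{equation}\label{sector}
p\,U(x)=-\int_{\partial S}x\cdot n(y)\,\big(K(y-x)-K(y)\big)d\sigma(y).
\end{equation}
By \eqref{strict}, in the open annulus the function $\pm(\Psi_*-c_*)$ is positive in $D^\sharp$ and negative outside its closure. Therefore, in $\{y_1>0\}$,
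\[
\chi=1\ \text{ where }U>0,\qquad \chi=0\ \text{ where }U<0,\qquad U(y_1,0)\ge0 .
\]

Suppose first that $\chi$ does not depend on $y_2$. Then it is a constant multiple of $\one_{\{y_1>0\}}$. For the half-plane, \eqref{sector} gives $p\,U(1,0)=\int_\RR\big(K(1,t)-K(0,t)\big)dt<0$. So the constant is zero and $\chi=0$.

Suppose now that $\chi$ depends on $y_2$. We claim that $U$ is strictly decreasing in $|x_2|$. Form the difference of two values of \eqref{w0} with the same $x_1$, and integrate first in $y_2$. The term with $\partial_2K(y)$ drops out by parity. Each $\chi(y_1,\cdot)$ is a superposition of indicator functions of symmetric intervals. The whole line contributes nothing. A bounded interval contributes a strictly decreasing function of $|x_2|$, because $K$ is even and strictly decreasing in its second variable. This proves the claim.

Hence $\{U=0\}$ is a null set and $\chi=\one_{\{U>0\}}$ in $\{y_1>0\}$. So $\chi$ is the indicator function of a symmetric sector of opening $\beta\in]0,\pi[$. The function $U$ vanishes on its two edges and nowhere else in $\{y_1\ge0\}$. For a unit vector $x$ on an edge, \eqref{sector} reads
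\[
0=p\,U(x)=c_\alpha\sin\beta\;J_\alpha(\beta),
\]
and therefore $\beta=\beta_\alpha$.

The proportion of the disc $\{|x-x_0|<\rho\}$ occupied by $D^\sharp$ is continuous in $\rho$. Its only possible cluster values as $\rho\to0$ are $0$ and $\beta_\alpha/2\pi$, so it converges to one of them. In the first case $x_0$ is a cusp. In the second case \eqref{w0} holds without extraction. Since $\partial D_*$ lies in the closed annulus and in $\{\Psi_*=c_*\}$, its two arcs at $x_0$ are tangent to the edges of the sector. Thus $D^\sharp$ has a corner of angle $\beta_\alpha$ at $x_0$. The proof of Theorem \ref{thm2} is complete. \qed

\end{document}
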